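\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rr}{\mathbf r}
\newcommand{\dd}{\mathbf d}
\newcommand{\ff}{\mathbf f}
\newcommand{\PP}{\mathcal P}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \slshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}\ }{\hfill$\blacksquare$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1.}\ }

\begin{document}

\title[Asymptotic Schur orthogonality and $R$-groups]
{Asymptotic Schur orthogonality and $R$-groups for reductive groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kazhdan and Yom Din that the matrix coefficients of an irreducible tempered representation, taken at arbitrary vectors of the Hilbert space, satisfy Schur's orthogonality relations asymptotically over large balls. The result holds for all reductive groups, connected or not, over all local fields. We first derive from the Plancherel theorem an upper bound which is uniform in the vectors. We then use the theory of $R$-groups to show that this bound is attained. Both invariants in the conjecture are computed. The order of growth is determined by the zeros of the Plancherel measure, and the generalized formal degree is proportional to the degree of the corresponding representation of the $R$-group.
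\end{abstract}

\maketitle

\section{Introduction}

The Schur orthogonality relations underlie most of what is known about the discrete series of a reductive group. They define the formal degree, and they lead to Harish-Chandra's integral formula for the character. For the other tempered representations the integrals diverge, but only polynomially. One can therefore integrate over a large ball, divide by the order of growth, and ask whether the relations reappear in the limit. We will show that they always do.

Let $F$ be a local field, archimedean or not, of any characteristic. Let $G$ be the group of $F$-points of a reductive $F$-group, with a fixed Haar measure, and let $G^0$ be the group of $F$-points of the identity component. Choose a rational representation $\tau$ of $G$ with finite kernel, and a norm on its space. Put
$$\rr(g)=\log\max\{\|\tau(g)\|,\|\tau(g)^{-1}\|\},\qquad G_{<r}=\{g\in G:\rr(g)<r\}.$$
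Kazhdan and Yom Din \cite{KY} made the following conjecture for $G$ semisimple and $\tau=\operatorname{Ad}$.

\begin{stmt}{Conjecture 1.1}
Let $(\pi,V)$ be an irreducible tempered unitary representation of $G$. There are an integer $\dd\ge0$ and a number $\ff>0$ such that, for all $v_1,v_2,v_3,v_4\in V$,
$$\lim_{r\to\infty}r^{-\dd}\int_{G_{<r}}\la\pi(g)v_1,v_2\ra\overline{\la\pi(g)v_3,v_4\ra}\,dg=\frac1{\ff}\,\la v_1,v_3\ra\overline{\la v_2,v_4\ra}.$$
\end{stmt}

Relations of this kind for certain representations of real groups go back to Midorikawa \cite{M}. For $K$-finite vectors the conjecture is proved in \cite{KY} when $F$ is non-archimedean, and by Aubert and La Rosa \cite{AL} when $F$ is archimedean. These proofs use asymptotic expansions of matrix coefficients, which are not available for general vectors. In \cite{KY} the full statement is verified for the spherical principal series of slowest decrease, for $SL_2(\mathbb R)$, and for $PGL_2(F)$ with $F$ a $p$-adic field of odd residual characteristic. As far as we know, the general case has remained open.

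Our treatment has three parts. The first is an estimate which holds for all vectors at once. Suppose that $G=G^0$. Then $\pi$ occurs, with some multiplicity $m_\pi$, in a representation $\Ind_P^G(\sigma)$, where $P=MN$ is a parabolic subgroup and $\sigma$ is a discrete series representation of $M$. Let $W(\sigma)$ be the stabilizer of $\sigma$ in $N_G(M)/M$, and let $\Phi_1^+$ be the set of positive reduced roots whose rank one Plancherel measure vanishes at $\sigma$. Then $W(\sigma)=W(\Phi_1)\rtimes R_\sigma$. The constituent $\pi$ corresponds to an irreducible projective representation $\rho$ of the $R$-group $R_\sigma$, and $m_\pi=\dim\rho$. Let $\fa$ be the real Lie algebra of the split component of $M$. We set
$$\dd=\dim\fa+2|\Phi_1^+|,\qquad \ff=\frac{m_\pi}{|W(\sigma)|}\,\kappa(\sigma).\eqno(1.1)$$
Here $\kappa(\sigma)>0$, given explicitly in (2.5), is the leading coefficient of the Plancherel density at $\sigma$ multiplied by an elementary factor.

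\begin{stmt}{Theorem 1.2}
Let $G=G^0$, and define $\dd$ and $\ff$ by {\rm(1.1)}. There is a function $\epsilon(r)\to0$ such that, for all $v,w\in V$ and $r\ge1$,
$$\int_{G_{<r}}|\la\pi(g)v,w\ra|^2\,dg\le(1+\epsilon(r))\,\frac{r^{\dd}}{\ff}\,\|v\|^2\|w\|^2.$$
\end{stmt}

The second part is a lower bound for $K$-finite vectors with the same constant. The reflections in $W(\Phi_1)$ produce a polynomial of degree $|\Phi_1^+|$ in the constant term, and averaging over $R_\sigma$ produces the factor $1/\dim\rho$. The two bounds together give the following theorem.

\begin{stmt}{Theorem 1.3}
Conjecture 1.1 holds for $G=G^0$, with $\dd$ and $\ff$ given by {\rm(1.1)}.
\end{stmt}

The third part concerns non-connected groups. We follow Goldberg and Herb \cite{GH} in inducing from a parabolic subgroup $P=MN$ of $G^0$ to all of $G$, and we write $W_G(\sigma)$ for the stabilizer of $\sigma$ in $N_G(M)/M$.

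\begin{stmt}{Theorem 1.4}
Conjecture 1.1 holds for every $G$. If $\pi$ occurs in $\Ind_P^G(\sigma)$ with multiplicity $m_\pi>0$, then $\dd$ and $\ff$ are given by {\rm(1.1)}, with $W_G(\sigma)$ in place of $W(\sigma)$.
\end{stmt}

As consequences, we obtain the orthogonality of inequivalent tempered representations, their $c$-temperedness in the sense of \cite{KY}, an integral formula for their characters, and a growth criterion for a function to be a matrix coefficient.

The idea taken from \cite{GH} is to read the structure of an induced representation from the pair $(\Phi_1,R_\sigma)$, and to carry this information from $G^0$ to $G$ by counting conjugates of constituents. For connected groups the $R$-group theory is due to Harish-Chandra, Knapp and Stein, and Silberger, in the form given to it by Arthur \cite{A2}. Our upper bound adapts the classical extremal problem for Christoffel functions \cite{N}. For functions on a Riemannian symmetric space, estimates of the same type were proved by Ionescu \cite{I} and Kaizuka \cite{Ka}. Our lower bound is a form of the Maass--Selberg relations (cf.\ \cite{A1}). We do not use the results of \cite{KY} or \cite{AL}. It would be interesting to have analogues in which the integral is replaced by a sum over a lattice, but we do not consider this here.

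In \S2 we fix measures and recall the Plancherel theorem. In \S3 we use intertwining operators to find the leading term of a matrix coefficient. Theorem 1.2 is proved in \S4, Theorem 1.3 and its consequences in \S5, and Theorem 1.4 in \S6. We close in \S7 with some examples.

\section{Basic Definitions}

Until \S6 we assume $G=G^0$. Fix a maximal split torus $A_0$, with Weyl group $W_0$. Let $K$ be a maximal compact subgroup in good position relative to $A_0$, special if $F$ is non-archimedean, and let $dk$ have mass one. Fix a Levi subgroup $M\supset A_0$ with split component $A$. Write $W(M)=N_G(M)/M$, and let $\PP(M)$ be the set of parabolic subgroups $Q=MN_Q$ with Levi component $M$. The opposite of $Q$ is $\bar Q=M\bar N_Q$, and $\delta_Q$ is the modular function of $Q$. The group $W(M)$ acts freely on $\PP(M)$, and each $s\in W(M)$ has a representative $\dot s\in K$.

Define $H_M:M\to\fa$ by $\la\chi,H_M(m)\ra=\log|\chi(m)|_F$ for rational characters $\chi$ of $M$. Put $H_Q(umk)=H_M(m)$ for $u\in N_Q$, $m\in M$, $k\in K$. We identify $\fa$ with its dual by means of a $W_0$-invariant inner product, with norm $\|\cdot\|$. Let $dH$ be Lebesgue measure on $\fa$, and let $d\nu$ be $(2\pi)^{-\dim\fa}$ times Lebesgue measure. The open chamber on which the roots of $Q$ are negative is denoted by $\fa_Q^-$. We also need the $W(M)$-invariant norm
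$$|H|=\max_\chi|\la\chi,H\ra|,$$
where $\chi$ runs over the weights of $A$ in $\tau$. Note that $\rr(gh)\le\rr(g)+\rr(h)$.

\begin{stmt}{Lemma 2.1}
{\rm(i)} For $a\in A$ we have $\rr(a)=|H_M(a)|+O(1)$.

\noindent{\rm(ii)} There is a constant $c_0$ such that $|H_Q(kg)|\le\rr(g)+c_0$ for $k\in K$, $g\in G$.

\noindent{\rm(iii)} Suppose that $Q,Q'\in\PP(M)$ are not conjugate under $W(M)$. Let $C\subset G$, $D\subset\fa_Q^-$ and $D'\subset\fa_{Q'}^-$ be compact. If $r$ is large, then $CaC\cap Ca'C=\emptyset$ for all $a,a'\in A$ with $H_M(a)\in rD$ and $H_M(a')\in rD'$.
\end{stmt}

\begin{pf}
Part (i) follows by diagonalizing $\tau(A)$. For (ii), write $kg=umk'$, so that $\rr(um)\le\rr(g)+c_0$. Let $E_\chi$ be a weight space of $A$ in $\tau$. The operator $\tau(um)$ is block triangular, and $\tau(m)|_{E_\chi}$ is one of its diagonal blocks. The determinant of this block has absolute value $\exp(\dim E_\chi\cdot\la\chi,H_M(m)\ra)$. Eigenvalues are bounded by the operator norm, so $\la\chi,H_M(m)\ra\le\rr(um)$. The inverse matrix gives the same bound for $-\chi$.

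If (iii) fails, there are $r_j\to\infty$ and $a_j,a_j'$ with $Ca_jC\cap Ca_j'C\ne\emptyset$, $H_M(a_j)/r_j\to H\in D$ and $H_M(a_j')/r_j\to H'\in D'$. Comparing operator norms in any rational representation of $G$, we find that $\max_\chi\la\chi,H\ra=\max_\chi\la\chi,H'\ra$, where $\chi$ runs over its weights. Every dominant character of $A_0$ has a positive multiple which is the highest weight of a rational representation. Hence $H'=sH$ for some $s\in W_0$. Since $H$ determines $M$ and $Q$, the element $s$ normalizes $M$ and carries $Q$ to $Q'$. This is a contradiction.
\end{pf}

We take the Haar measures on the root groups of $A$ used in \cite{HC3} and \cite{W}. For these measures the integral $\int_{\bar N_Q}\delta_Q(m_Q(\bar u))\,d\bar u$, where $\bar u\in N_Qm_Q(\bar u)K$, is independent of $Q$. We multiply all of them by one constant so that this integral equals $1$. There is then a Haar measure on $M$, independent of $Q$, such that
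$$dg=\delta_Q(m)^{-1}\,du\,dm\,d\bar u\qquad\text{for }g=um\bar u\in N_QM\bar N_Q.\eqno(2.1)$$
The Haar measure on $A$ is fixed by the case $\omega=1$ of the next lemma.

\begin{stmt}{Lemma 2.2}
Let $\omega$ be a unitary character of $A$ and let $h\in C_c(\fa)$. As $r\to\infty$,
$$r^{-\dim\fa}\int_A\omega(a)\,h(H_M(a)/r)\,da$$
tends to $\int_\fa h(H)\,dH$ if $\omega=1$, and to $0$ otherwise.
\end{stmt}

\begin{pf}
The map $H_M$ has compact kernel on $A$, and its image is either $\fa$ or a lattice. This gives the first case. If $\omega(a_0)\neq1$, the substitution $a\mapsto aa_0$ multiplies the expression by $\omega(a_0)$, up to an error which tends to $0$ by the uniform continuity of $h$.
\end{pf}

Let $\Xi$ be Harish-Chandra's spherical function. The $K$-finite matrix coefficients of an irreducible tempered representation are bounded by multiples of $\Xi$. For $K$-fixed unit vectors in any tempered representation the bound is $\Xi$ itself \cite{CHH}. Moreover $\Xi^2(1+\rr)^{-n}$ is integrable for large $n$ \cite{HC1,W}. The following crude estimate is the well-known property of rapid decay.

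\begin{stmt}{Lemma 2.3}
There are constants $C$ and $n$ such that $\|\pi'(f)\|\le Cr^n\|f\|_2$ whenever $\pi'$ is tempered, $r\ge1$, and $f\in L^2(G)$ vanishes outside $G_{<r}$.
\end{stmt}

\begin{pf}
It is enough to treat the left regular representation $\lambda$. For $x,y\in L^2(G)$ we have $\la\lambda(f)x,y\ra=\iint f(gh^{-1})x(h)\overline{y(g)}\,dg\,dh$. Replace $g,h$ by $k_1g,k_2h$, average over $K\times K$, and apply the Cauchy--Schwarz inequality. We obtain
$$|\la\lambda(f)x,y\ra|\le\int_G f^\natural(g)\la\lambda(g)x^\flat,y^\flat\ra\,dg\le\|x\|_2\|y\|_2\int_Gf^\natural(g)\,\Xi(g)\,dg.$$
Here $f^\natural(g)^2$ is the mean of $|f|^2$ over $KgK$, and $x^\flat(g)^2$ is the mean of $|x|^2$ over $Kg$. Since $\|f^\natural\|_2=\|f\|_2$ and $f^\natural$ is supported where $\rr\le r+O(1)$, the lemma follows.
\end{pf}

Now let $\sigma$ be an irreducible unitary representation of $M$ which is square integrable modulo $A$. Let $d(\sigma)$ be its formal degree for the measure $dm/da$. For $\nu\in\fa$ put $\sigma_\nu(m)=e^{i\la\nu,H_M(m)\ra}\sigma(m)$. We write $I_Q(\sigma_\nu)$ for the representation of $G$ by right translations on the functions satisfying $x(umg)=\delta_Q(m)^{1/2}\sigma_\nu(m)x(g)$, with the inner product
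$$\la x,y\ra=\int_K\la x(k),y(k)\ra\,dk=\int_{\bar N_Q}\la x(\bar u),y(\bar u)\ra\,d\bar u.\eqno(2.2)$$
By restriction to $K$, all the $I_Q(\sigma_\nu)$ are realized on one Hilbert space. They are tempered, and every irreducible tempered representation is a summand of some $I_P(\sigma)$.

Let $J_{Q'|Q}(\sigma_\nu):I_Q(\sigma_\nu)\to I_{Q'}(\sigma_\nu)$ be the standard intertwining operator, defined by meromorphic continuation of the integral over $N_{Q'}\cap\bar N_Q$. We recall its properties from \cite{HC3,KS,S1,W}. It factors into operators attached to adjacent parabolic subgroups. For $\nu\in\fa$ its adjoint is $J_{Q|Q'}(\sigma_\nu)$, and
$$J_{Q|Q'}(\sigma_\nu)J_{Q'|Q}(\sigma_\nu)=\prod_\alpha\mu_\alpha(\sigma_\nu)^{-1},\eqno(2.3)$$
the product being over the reduced roots of $A$ which are positive for $Q$ and negative for $Q'$. The rank one Plancherel measure $\mu_\alpha(\sigma_\nu)=\mu_{-\alpha}(\sigma_\nu)$ is a non-negative real analytic function of $\la\alpha,\nu\ra$, and its zeros have order two. Further $\mu_{s\alpha}(s\sigma)=\mu_\alpha(\sigma)$ for $s\in W(M)$. We put $\mu=\prod_{\alpha>0}\mu_\alpha$.

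Fix $P\in\PP(M)$. Let $\Phi_1$ be the set of reduced roots with $\mu_\alpha(\sigma)=0$, let $\Phi_1^+$ consist of those positive for $P$, and put
$$\ell=|\Phi_1^+|,\qquad\varpi(\nu)=\prod_{\alpha\in\Phi_1^+}\la\alpha,\nu\ra,\qquad b=\varpi(\partial)\varpi.$$
Here $\varpi(\partial)$ is the constant coefficient differential operator defined by $\varpi$, so $b$ is a positive number. The group $W(\sigma)$ preserves $\Phi_1$. Hence $\varpi(t\nu)=\varepsilon(t)\varpi(\nu)$ for $t\in W(\sigma)$, where $\varepsilon(t)=\pm1$. Near $\nu=0$ we have
$$\mu(\sigma_\nu)=c(\nu)\,\varpi(\nu)^2,\eqno(2.4)$$
with $c$ analytic and positive. The constant in (1.1) is
$$\kappa(\sigma)=d(\sigma)\,c(0)\,b^2\Big(\int_{|H|\le1}\varpi(H)^2\,dH\Big)^{-1}.\eqno(2.5)$$

With our measures, Harish-Chandra's Plancherel theorem (\cite{HC3}, \cite[Th\'eor\`eme VIII.1.1]{W}) takes the following form. The contribution of the conjugacy class of $M$ to $\|f\|_2^2$ is the integral of $\|I_P(\sigma',f)\|_{HS}^2$ over the discrete series $\sigma'$ of $M$, against the measure given near $\sigma'$ by $|W(M)|^{-1}d(\sigma')\mu(\sigma'_\nu)\,d\nu$. A small neighborhood of $\sigma$ has $[W(M):W(\sigma)]$ disjoint conjugates. Keeping only these, we get the inequality we need.

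\begin{stmt}{Proposition 2.4}
There is a neighborhood $U$ of $0$ in $\fa$ such that, for all $f\in L^1(G)\cap L^2(G)$,
$$\frac{d(\sigma)}{|W(\sigma)|}\int_U\|I_P(\sigma_\nu,f)\|_{HS}^2\,\mu(\sigma_\nu)\,d\nu\le\|f\|_2^2.$$
\end{stmt}

\section{Intertwining Operators}

Our aim in this section is the leading term of a $K$-finite matrix coefficient of a constituent of $I_P(\sigma)$. We call a family of operators analytic if it is real analytic near $\nu=0$ on each $K$-isotypic subspace. For each $\alpha$ choose a real analytic square root $\mu_\alpha^{1/2}$ of $\mu_\alpha(\sigma_\nu)$ near $\nu=0$. It changes sign when $\alpha\in\Phi_1$.

\begin{stmt}{Lemma 3.1}
With the product taken as in {\rm(2.3)}, the operators $\prod_\alpha\mu_\alpha^{1/2}\cdot J_{Q'|Q}(\sigma_\nu)$ form an analytic family of unitary intertwining operators.
\end{stmt}

\begin{pf}
We may assume that $Q$ and $Q'$ are adjacent. The operator is then a meromorphic function of the one variable $\la\alpha,\nu\ra$. By (2.3) it is unitary for small real non-zero values of this variable, so it has no pole at $0$.
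\end{pf}

Fix $Q\in\PP(M)$ and $s\in W(M)$. We apply Lemma 3.1 to $J_{s^{-1}Qs|P}$ and follow it by left translation by $\dot s$. This gives an analytic family of unitary intertwining operators
$$A_s(\nu):I_P(\sigma_\nu)\to I_Q(s\sigma_\nu),$$
where $s\sigma_\nu(m)=\sigma_\nu(\dot s^{-1}m\dot s)$. We also put
$$B_s(\nu)=\varpi(\nu)\,J_{\bar Q|Q}(s\sigma_\nu)A_s(\nu):I_P(\sigma_\nu)\to I_{\bar Q}(s\sigma_\nu).$$
By Lemma 3.1 and (2.4), the family $B_s(\nu)$ is analytic and $c(\nu)^{1/2}B_s(\nu)$ is unitary. We write $A_s=A_s(0)$ and $B_s=B_s(0)$.

For $t\in W(\sigma)$, take $Q=P$ and compose with a unitary equivalence $t\sigma\simeq\sigma$. We get an analytic unitary family $R(t,\nu):I_P(\sigma_\nu)\to I_P(\sigma_{t\nu})$. The operators $R(t)=R(t,0)$ are scalar multiples of the usual normalized self-intertwining operators of $I_P(\sigma)$.

\begin{stmt}{Theorem 3.2 {\rm(\cite{HC3,KS,S1,S2}; see \cite[\S2]{A2})}}
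The map $t\mapsto R(t)$ is a projective representation of $W(\sigma)$ whose image spans the commuting algebra of $I_P(\sigma)$. The operator $R(t)$ is scalar for $t\in W(\Phi_1)$, and $W(\sigma)=W(\Phi_1)\rtimes R_\sigma$, where $R_\sigma$ is the stabilizer of $\Phi_1^+$.
\end{stmt}

Let $(\pi,V)$ be an irreducible constituent of $I_P(\sigma)$. By Theorem 3.2, the $R(t)$ define an irreducible unitary projective representation on $\operatorname{Hom}_G(V,I_P(\sigma))$. Its restriction to $R_\sigma$ is, up to duality, the representation $\rho$ of the introduction. Choose isometric $G$-embeddings $\iota_1,\dots,\iota_{m_\pi}$ of $V$ in $I_P(\sigma)$ with orthogonal images.

\begin{stmt}{Lemma 3.3}
For $v,w\in V$,
$$\sum_{t\in W(\sigma)}R(t)\iota_1v\otimes\overline{R(t)\iota_1w}=\frac{|W(\sigma)|}{m_\pi}\sum_{j=1}^{m_\pi}\iota_jv\otimes\overline{\iota_jw}.$$
\end{stmt}

\begin{pf}
Write $R(t)\iota_1=\sum_j\rho_j(t)\iota_j$. Schur orthogonality for irreducible unitary projective representations of a finite group gives $\sum_t\rho_j(t)\overline{\rho_k(t)}=\delta_{jk}|W(\sigma)|/m_\pi$.
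\end{pf}

We next recall Harish-Chandra's theory of the constant term. It is in \cite{HC1,HC2,HC3} for archimedean $F$ (see also \cite[\S7]{A1}), and in \cite[III.5, V.1, VI.2]{W} for non-archimedean $F$.

\begin{stmt}{Theorem 3.4 {\rm(Harish-Chandra)}}
Let $x,y$ be $K$-finite vectors, let $\phi_\nu(g)=\la I_P(\sigma_\nu,g)x,y\ra$, and let $Q\in\PP(M)$. There are functions $\phi_\nu^Q$ on $M$, with $\phi^Q_\nu(m)$ continuous in $\nu\in\fa$, which have the following properties.

\noindent{\rm(i)} If $D\subset\fa_Q^-$ is compact, then $\delta_Q(ma)^{-1/2}\phi_\nu(ma)-\phi_\nu^Q(ma)\to0$ as $r\to\infty$, uniformly for $m$ in a compact set and $a\in A$ with $H_M(a)\in rD$.

\noindent{\rm(ii)} For $\nu$ in general position, $I_P(\sigma_\nu)$ is irreducible and
$$\phi_\nu^Q(m)=\sum_{s\in W(M)}\big\la s\sigma_\nu(m)(T_sx)(1),\,(J_{\bar Q|Q}(s\sigma_\nu)T_sy)(1)\big\ra,$$
where $T_s$ is any unitary equivalence from $I_P(\sigma_\nu)$ to $I_Q(s\sigma_\nu)$.
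\end{stmt}

The term for $s$ in (ii) is usually written
$$\big\la s\sigma_\nu(m)(J_{s^{-1}Qs|P}\,x)(\dot s^{-1}),\,(J_{s^{-1}\bar Qs|P}\,y)(\dot s^{-1})\big\ra.$$
The two expressions agree by (2.3), because $T_s$ is unique up to a scalar of absolute value one.

Let $S$ be a set of representatives for $W(M)/W(\sigma)$. The representations $s\sigma$, $s\in S$, are pairwise inequivalent. Let $\omega_s$ be the character by which $A$ acts in $s\sigma$. For $K$-finite $v,w\in V$ define
$$\Psi_s(g_1,m,g_2)=\sum_{j=1}^{m_\pi}\big\la s\sigma(m)(A_s\iota_jv)(g_2),\,(B_s\iota_jw)(g_1^{-1})\big\ra,$$
where $g_1,g_2\in G$ and $m\in M$.

\begin{stmt}{Proposition 3.5}
Let $\phi(g)=\la\pi(g)v,w\ra$, with $v$ and $w$ $K$-finite, and let $D\subset\fa_Q^-$ be compact. As $r\to\infty$,
$$\delta_Q(ma)^{-1/2}\phi(uma\bar u)=\frac{i^\ell\,|W(\sigma)|}{b\,m_\pi}\sum_{s\in S}\omega_s(a)\,\varpi(s^{-1}H_M(a))\,\Psi_s(u,m,\bar u)+o(r^\ell),$$
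uniformly for $(u,m,\bar u)$ in a compact subset of $N_Q\times M\times\bar N_Q$ and $a\in A$ with $H_M(a)\in rD$.
\end{stmt}

\begin{pf}
First suppose that $u=\bar u=1$. Apply Theorem 3.4 with $x=\iota_1v$ and $y=\iota_1w$, so that $\phi_0=\phi$. For the element $st$, with $s\in S$ and $t\in W(\sigma)$, we use the unitary equivalence $A_s(t\nu)R(t,\nu)$ onto $I_Q(s\sigma_{t\nu})$. Since $\varpi(\nu)=\varepsilon(t)\varpi(t\nu)$, part (ii) gives
$$\varpi(\nu)\phi_\nu^Q(m)=\sum_{s\in S}\sum_{t\in W(\sigma)}\varepsilon(t)\,e^{i\la st\nu,H_M(m)\ra}\,\Theta_{s,t}(\nu,m),$$
where
$$\Theta_{s,t}(\nu,m)=\big\la s\sigma(m)(A_s(t\nu)R(t,\nu)x)(1),\,(B_s(t\nu)R(t,\nu)y)(1)\big\ra.$$
The right side is analytic near $\nu=0$, and $\phi^Q_\nu(m)$ is continuous. Therefore the Taylor series of the right side begins with $\phi_0^Q(m)\varpi(\nu)$. Applying $\varpi(\partial)$ at $\nu=0$ yields $b\,\phi_0^Q(m)$.

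Now replace $m$ by $ma$ and put $H=H_M(a)$. We have $\Theta_{s,t}(\nu,ma)=\omega_s(a)\Theta_{s,t}(\nu,m)$. If all $\ell$ derivatives fall on $e^{i\la st\nu,H\ra}$, they produce
$$i^\ell\varpi(t^{-1}s^{-1}H)=i^\ell\varepsilon(t)\,\varpi(s^{-1}H).$$
Every other term is $O(r^{\ell-1})$. The signs $\varepsilon(t)$ cancel, so
$$b\,\phi_0^Q(ma)=i^\ell\sum_{s\in S}\omega_s(a)\varpi(s^{-1}H)\sum_{t\in W(\sigma)}\Theta_{s,t}(0,m)+O(r^{\ell-1}).$$
By Lemma 3.3 the inner sum is $|W(\sigma)|m_\pi^{-1}\Psi_s(1,m,1)$. Theorem 3.4(i) now proves the assertion in this case. The $K$-translates of $v$ and $w$ span finite dimensional spaces. Hence the same formula holds, uniformly, when $u$ and $\bar u$ are replaced by elements $k_1,k_2$ of $K$.

In general write $u=k_1m_1\bar u_1$ and $\bar u=u_2m_2k_2$, with $k_j\in K$, $m_j\in M$, $\bar u_1\in\bar N_Q$ and $u_2\in N_Q$ all bounded. Call an element of $G$ small if it tends to $1$ exponentially fast in $r$. The element $u_2'=(ma)u_2(ma)^{-1}$ is small. Since $Q\bar N_Q$ is open, $\bar u_1u_2'=q\bar u_1'$ with $q\in Q$ small and $\bar u_1'\in\bar N_Q$ bounded. The element $(ma)^{-1}\bar u_1'(ma)$ is small as well. Thus
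$$uma\bar u=e_1ge_2,\qquad g=k_1m_1mam_2k_2,$$
with $e_1,e_2$ small.

If $F$ is non-archimedean, then $\phi(e_1ge_2)=\phi(g)$ for large $r$. If $F$ is archimedean, the first derivatives of $\phi$ on either side are $K$-finite coefficients of $\pi$, and so are $O(\Xi)$. Also $\Xi(g)\le C\delta_Q(a)^{1/2}r^n$ for some $C$ and $n$. In both cases $\phi(uma\bar u)-\phi(g)=o(\delta_Q(a)^{1/2})$. Finally, the transformation laws in $I_Q(s\sigma)$ and $I_{\bar Q}(s\sigma)$ give
$$\delta_Q(m_1m_2)^{1/2}\,\Psi_s(k_1,m_1mm_2,k_2)=\Psi_s(u,m,\bar u).$$
The proposition follows from the case already proved.
\end{pf}

\begin{stmt}{Lemma 3.6}
Let $v,w$ be $K$-finite unit vectors. If $s,s'\in S$ and $\omega_s=\omega_{s'}$, then
$$\int_{N_Q}\int_{M/A}\int_{\bar N_Q}\Psi_s\overline{\Psi_{s'}}\,d\bar u\,dm\,du=\delta_{ss'}\,\frac{m_\pi}{d(\sigma)\,c(0)}.$$
\end{stmt}

\begin{pf}
Suppose $s=s'$. By the orthogonality relations for the discrete series of $M$ and by (2.2), the integral equals
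$$d(\sigma)^{-1}\sum_{j,k}\la A_s\iota_jv,A_s\iota_kv\ra\,\overline{\la B_s\iota_jw,B_s\iota_kw\ra}.$$
Since $A_s$ and $c(0)^{1/2}B_s$ are unitary, this is the stated value. In particular the integrals converge absolutely. If $s\ne s'$, the integral over $M/A$ vanishes because $s\sigma\not\simeq s'\sigma$.
\end{pf}

\section{An Upper Bound for Arbitrary Vectors}

We keep $\pi\subset I_P(\sigma)$ and define $\dd,\ff$ by (1.1), so that $\dd=\dim\fa+2\ell$. The point of this section is that the dependence of $I_P(\sigma_\nu,f)$ on $\nu$ is controlled by the support of $f$ alone, whatever vectors it is tested on. We begin with an inequality on $\fa$.

\begin{stmt}{Lemma 4.1}
Let $E(\nu)=\int_\fa h(H)e^{i\la\nu,H\ra}\,dH$, where $h\in C_c^\infty(\fa)$ is supported in $\{|H|\le r\}$. Then
$$b^2\,|E(0)|^2\le r^{\dd}\int_{|H|\le1}\varpi(H)^2\,dH\cdot\int_\fa|E(\nu)|^2\varpi(\nu)^2\,d\nu.$$
\end{stmt}

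\begin{pf}
The function $\varpi E$ is the Fourier transform of a derivative $h_1$ of $h$. Its Taylor series at $0$ begins with $E(0)\varpi$. Applying $\varpi(\partial)$ at $0$, we get
$$b\,E(0)=i^\ell\int_{|H|\le r}h_1(H)\,\varpi(H)\,dH.$$
Now use the Cauchy--Schwarz inequality, Parseval's formula, and the homogeneity of $\varpi$.
\end{pf}

\begin{stmt}{Proposition 4.2}
There is a function $\epsilon(r)\to0$ such that
$$\|\pi(f)\|^2\le(1+\epsilon(r))\,\ff^{-1}r^{\dd}\,\|f\|_2^2$$
for all $r\ge1$ and all $f\in L^2(G)$ which vanish outside $G_{<r}$.
\end{stmt}

\begin{pf}
By Lemma 2.3 we may assume that $r$ is large. Let $\|f\|_2=1$, let $v,w\in V$ be arbitrary unit vectors, and put
$$L(\nu)=\frac1{m_\pi}\sum_{j=1}^{m_\pi}\la I_P(\sigma_\nu,f)\iota_jv,\iota_jw\ra.$$
Then $L(0)=\la\pi(f)v,w\ra$. None of the constants below depends on $f$, $v$ or $w$. We record three properties of $L$.

First, the vectors $\iota_jv$ are orthonormal, and so are the $\iota_jw$. Hence $|L(\nu)|^2\le m_\pi^{-1}\|I_P(\sigma_\nu,f)\|_{HS}^2$, and Proposition 2.4 gives
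$$\int_U|L(\nu)|^2\mu(\sigma_\nu)\,d\nu\le\frac{|W(\sigma)|}{m_\pi\,d(\sigma)}.\eqno(4.1)$$
Second, by Lemma 2.3,
$$|L(\nu)|\le Cr^n\qquad\text{for all }\nu\in\fa.\eqno(4.2)$$
Third, for any vectors $x,y$ in the Hilbert space of $I_P(\sigma)$ we have
$$\la I_P(\sigma_\nu,g)x,y\ra=\int_Ke^{i\la\nu,H_P(kg)\ra}\,\big\la(I_P(\sigma,g)x)(k),y(k)\big\ra\,dk.$$
By Lemma 2.1(ii), $L$ is therefore the Fourier transform of a finite measure supported in $\{|H|\le r+c_0\}$.

Fix a non-negative $\psi\in C_c^\infty(\fa)$ of integral $1$, supported in $\{|H|\le1\}$. Its Fourier transform $\hat\psi$ is rapidly decreasing, and $|\hat\psi|\le\hat\psi(0)=1$. Put $E(\nu)=L(\nu)\hat\psi(r^{1/2}\nu)$. Then $E(0)=L(0)$, and Lemma 4.1 applies to $E$ with radius $r+r^{1/2}+c_0$.

We split the integral of $|E|^2\varpi^2$ at $\|\nu\|=r^{-1/4}$. On the outer region $\|r^{1/2}\nu\|\ge r^{1/4}$. By (4.2) and the rapid decrease of $\hat\psi$, this region contributes $o(1)$. On the inner region, (2.4) gives $\varpi(\nu)^2\le(1+o(1))c(0)^{-1}\mu(\sigma_\nu)$. Using (4.1) we conclude that
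$$\int_\fa|E|^2\varpi^2\,d\nu\le(1+o(1))\,\frac{|W(\sigma)|}{m_\pi\,d(\sigma)\,c(0)}.$$
Lemma 4.1 and (2.5) now give $|L(0)|^2\le(1+o(1))\,\ff^{-1}r^{\dd}$.
\end{pf}

\begin{pf}[Proof of Theorem 1.2]
Let $f(g)=\overline{\la\pi(g)v,w\ra}$ for $g\in G_{<r}$, and $f(g)=0$ otherwise. Then
$$\|f\|_2^2=\la\pi(f)v,w\ra\le\|\pi(f)\|\,\|v\|\,\|w\|.$$
Apply Proposition 4.2.
\end{pf}

\section{The Orthogonality Relations}

It remains to show that the bound of \S4 is attained. For this we may restrict the integral to the part of $G_{<r}$ on which Proposition 3.5 applies. No estimates near the walls of the chambers are needed.

\begin{stmt}{Proposition 5.1}
If $v,w\in V$ are $K$-finite unit vectors, then
$$\liminf_{r\to\infty}\,r^{-\dd}\int_{G_{<r}}|\la\pi(g)v,w\ra|^2\,dg\ge\ff^{-1}.$$
\end{stmt}

\begin{pf}
Let $\mathcal Q$ be a set of representatives for the orbits of $W(M)$ on $\PP(M)$. Let $\Omega\subset M$ be a Borel set of representatives for $M/A$, with the measure $dm/da$. For each $Q\in\mathcal Q$ choose a relatively compact Borel set $X_Q\subset N_Q\times\Omega\times\bar N_Q$. Choose also a continuous function $\theta_Q:\fa\to[0,1]$ with compact support in $\{H\in\fa_Q^-:|H|<1\}$.

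Consider the sets
$$\{uma\bar u:\ (u,m,\bar u)\in X_Q,\ a\in A,\ \theta_Q(H_M(a)/r)\ne0\},\qquad Q\in\mathcal Q.$$
For large $r$ they lie in $G_{<r}$ and are pairwise disjoint, by Lemma 2.1(i) and (iii). In each of them the expression $uma\bar u$ is unique. Write $\phi(g)=\la\pi(g)v,w\ra$. By (2.1),
$$\int_{G_{<r}}|\phi|^2\ge\sum_{Q\in\mathcal Q}\int_{X_Q}\int_A\theta_Q(H_M(a)/r)\,\delta_Q(ma)^{-1}|\phi(uma\bar u)|^2.$$
Insert Proposition 3.5 and divide by $r^{\dd}$. By Lemma 2.2, the right side tends to
$$\frac{|W(\sigma)|^2}{b^2m_\pi^2}\sum_{Q\in\mathcal Q}\ \sum_{\omega_s=\omega_{s'}}\ \int_\fa\theta_Q(H)\,\varpi(s^{-1}H)\,\varpi(s'^{-1}H)\,dH\int_{X_Q}\Psi_s\overline{\Psi_{s'}}.$$
Let the $X_Q$ increase to $N_Q\times\Omega\times\bar N_Q$ and apply Lemma 3.6. Then let the $\theta_Q$ increase to $1$. The lower limit in the proposition is thus at least
$$\frac{|W(\sigma)|^2}{b^2\,m_\pi\,d(\sigma)\,c(0)}\sum_{Q\in\mathcal Q}\int_{H\in\fa_Q^-,\,|H|<1}\ \sum_{s\in S}\varpi(s^{-1}H)^2\,dH.$$
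The integrand is $W(M)$-invariant. The chambers $\fa_Q^-$, $Q\in\mathcal Q$, form a fundamental domain for $W(M)$, up to a null set. Since $|S|=|W(M)|/|W(\sigma)|$, the sum over $\mathcal Q$ equals $|W(\sigma)|^{-1}\int_{|H|\le1}\varpi(H)^2\,dH$. By (1.1) and (2.5), the whole expression is $\ff^{-1}$.
\end{pf}

\begin{pf}[Proof of Theorem 1.3]
Let $p_r(v,w)$ be the norm of $r^{-\dd/2}\la\pi(\cdot)v,w\ra$ in $L^2(G_{<r})$. If $v$ and $w$ are $K$-finite, Theorem 1.2 and Proposition 5.1 give
$$\lim_{r\to\infty}p_r(v,w)^2=\ff^{-1}\|v\|^2\|w\|^2.\eqno(5.1)$$
By Theorem 1.2 there is a constant $C$, independent of $r\geq1$, such that
$$|p_r(v,w)-p_r(v',w')|\le C\big(\|v-v'\|\,\|w\|+\|v'\|\,\|w-w'\|\big).$$
The $K$-finite vectors are dense, so (5.1) holds for all $v,w\in V$. Polarizing first in $v$ and then in $w$ gives the relation for four vectors.
\end{pf}

It follows from (5.1) that, for every $c>0$ and all $v,w\in V$,
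$$\int_{G_{<r+c}\smallsetminus G_{<r-c}}|\la\pi(g)v,w\ra|^2\,dg=o(r^{\dd}).\eqno(5.2)$$
If $g_1,g_2$ range over a compact set, the symmetric difference of $G_{<r}$ and $g_1G_{<r}g_2$ lies in such a shell. Together with Theorem 1.2, this says that every irreducible tempered representation is $c$-tempered in the sense of \cite{KY}.

\begin{stmt}{Corollary 5.2}
Let $(\pi,V)$ and $(\pi',V')$ be inequivalent irreducible tempered representations, with exponents $\dd$ and $\dd'$. For all $v,w\in V$ and $v',w'\in V'$,
$$\int_{G_{<r}}\la\pi(g)v,w\ra\overline{\la\pi'(g)v',w'\ra}\,dg=o\big(r^{(\dd+\dd')/2}\big).$$
\end{stmt}

\begin{pf}
Fix $w$ and $w'$, and divide the integral by $r^{(\dd+\dd')/2}$. By Theorem 1.2 we get a bounded family of sesquilinear forms on $V\times V'$. By (5.2), every weak limit point as $r\to\infty$ is $G$-invariant. It is therefore zero.
\end{pf}

\begin{stmt}{Corollary 5.3}
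Let $\Theta_\pi$ be the character of $\pi$. For all $v,w\in V$ and $f\in C_c^\infty(G)$,
$$\lim_{r\to\infty}\frac{\ff}{r^{\dd}}\int_{G_{<r}}\int_Gf(x)\,\la\pi(g^{-1}xg)v,w\ra\,dx\,dg=\la v,w\ra\,\Theta_\pi(f).$$
\end{stmt}

\begin{pf}
The inner integral is $\la T\pi(g)v,\pi(g)w\ra$ with $T=\pi(f)$. If $T$ is replaced by an operator of rank one, the limit is $\la v,w\ra\operatorname{tr}T$ by Theorem 1.3. By Theorem 1.2 the normalized integrals are uniformly bounded for the trace norm. Hence the formula holds for every trace class operator, and in particular for $\pi(f)$.
\end{pf}

For non-archimedean $F$ and smooth vectors, Corollary 5.3 is in \cite{KY}. For the last corollary, let $V_K$ be the space of $K$-finite vectors. Let $T:V_K\to C^\infty(G)$ be a linear map which commutes with the right action of $G$ if $F$ is non-archimedean, and with that of $(\mathfrak g,K)$ if $F$ is archimedean.

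\begin{stmt}{Corollary 5.4}
Let $v\in V_K$ be non-zero. Then $T$ has the form $v'\mapsto\la\pi(\cdot)v',w\ra$, for some $w\in V$, if and only if
$$\liminf_{r\to\infty}\,r^{-\dd}\int_{G_{<r}}|Tv|^2\,dg<\infty.$$
\end{stmt}

\begin{pf}
The condition is necessary by Theorem 1.2. For the converse, let $Y$ be a finite set of $K$-types, and let $T_Y$ be $T$ followed by the projection on these types for the left action of $K$. The functional $v'\mapsto(T_Yv')(1)$ is $K$-finite, so it is given by a vector $w_Y\in V_K$. Then $T_Yv'=\la\pi(\cdot)v',w_Y\ra$. In the archimedean case this holds because both sides are analytic and have the same Taylor series along $K$.

The projection does not increase the $L^2$ norm on the left $K$-invariant set $KG_{<r-c}$, which lies in $G_{<r}$ for a suitable $c$. By (5.1) the norms $\|w_Y\|$ are bounded. The $w_Y$ are therefore the projections of a single vector $w\in V$, and this vector represents $T$.
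\end{pf}

\head{Remark 5.5}
When $F=\mathbb R$ and $v$ is $K$-fixed, Corollary 5.4 is a form of Strichartz's conjecture \cite{St} on the range of the Poisson transform, which was treated in \cite{I} and \cite{Ka}. The corollary allows any $K$-type and any tempered representation.

\section{Non-connected Groups}

We now drop the assumption that $G=G^0$. The subgroup $G^0$ is open and normal of finite index, and we give it the restriction of the Haar measure of $G$. Let $(\pi,V)$ be an irreducible tempered representation of $G$. Let $\pi_0$ be an irreducible constituent of its restriction to $G^0$, with multiplicity $e$, and let $G_{\pi_0}$ be the stabilizer in $G$ of the class of $\pi_0$. By Clifford theory,
$$\pi|_{G^0}\simeq e\sum_{g\in G/G_{\pi_0}}\pi_0^g.$$
Let $\dd$ and $\ff_0$ be the invariants of $\pi_0$. Conjugation by an element of $G$ preserves Haar measure and changes $\rr$ by a bounded amount. Thus all the $\pi_0^g$ have the same invariants.

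\begin{stmt}{Lemma 6.1}
Conjecture 1.1 holds for $\pi$, with exponent $\dd$ and with $\ff=e\,\ff_0/[G_{\pi_0}:G^0]$.
\end{stmt}

\begin{pf}
Decompose the four vectors according to a decomposition of $V$ into irreducible $G^0$-summands. By Theorem 1.3 and Corollary 5.2, the normalized integral over $G^0\cap G_{<r}$ has a limit. By (5.2) the same is true on every coset of $G^0$. The limit over $G_{<r}$ is bounded, and by (5.2) it is invariant under $G\times G$. By Schur's lemma it is a multiple of $\la v_1,v_3\ra\overline{\la v_2,v_4\ra}$.

To find the multiple, let $p$ be the orthogonal projection on an irreducible $G^0$-subspace, and take all four vectors equal to a unit vector $v$ in that subspace. The coset $xG^0$ contributes $\ff_0^{-1}\|p\,\pi(x)^{-1}v\|^2$. The multiple is therefore $\ff_0^{-1}\la Zv,v\ra$, where
$$Z=\sum_{x\in G/G^0}\pi(x)\,p\,\pi(x)^{-1}.$$
The operator $Z$ commutes with $G$, so it is a scalar. The finite dimensional algebra $\operatorname{End}_{G^0}(V)$ has a trace which takes the value $1$ on every minimal projection. This trace is $[G:G^0]$ on $Z$ and $e[G:G_{\pi_0}]$ on the identity. Hence $Z=[G_{\pi_0}:G^0]/e$.
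\end{pf}

Let $P=MN$ be a parabolic subgroup of $G^0$ and $\sigma$ a discrete series representation of $M$. Suppose that $\pi$ occurs in $\Ind_P^G(\sigma)$ with multiplicity $m_\pi>0$. By Frobenius reciprocity we may choose $\pi_0$ so that it occurs in $\Ind_P^{G^0}(\sigma)$, say with multiplicity $m_0$. The next lemma is the count made in \cite[Lemmas 4.2--4.4]{GH}. We repeat it because we do not assume that $G/G^0$ is abelian or that $F$ is $p$-adic.

\begin{stmt}{Lemma 6.2}
We have
$$\frac{m_\pi}{|W_G(\sigma)|}=\frac{e}{[G_{\pi_0}:G^0]}\cdot\frac{m_0}{|W_{G^0}(\sigma)|}.$$
\end{stmt}

\begin{pf}
Let $N_G(\sigma)$ be the preimage of $W_G(\sigma)$ in $N_G(M)$, and put $G_\sigma=N_G(\sigma)G^0$. By Harish-Chandra's disjointness theorem, two representations of $G^0$ induced from discrete series are equivalent if the inducing data are conjugate under $G^0$, and are disjoint otherwise. Hence $\pi_0^g$ occurs in $\Ind_P^{G^0}(\sigma)$ exactly when $g\in G_\sigma$, and its multiplicity is then $m_0$. In particular $G_{\pi_0}\subset G_\sigma$. Frobenius reciprocity gives $m_\pi=e\,m_0\,[G_\sigma:G_{\pi_0}]$. On the other hand, $|W_G(\sigma)|=|W_{G^0}(\sigma)|\,[G_\sigma:G^0]$. Dividing one equation by the other proves the lemma.
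\end{pf}

\begin{pf}[Proof of Theorem 1.4]
By Theorem 1.3, $\ff_0=m_0\kappa(\sigma)/|W_{G^0}(\sigma)|$. Lemmas 6.1 and 6.2 then give $\ff=m_\pi\kappa(\sigma)/|W_G(\sigma)|$.
\end{pf}

\head{Remark 6.3}
Suppose that $F$ is $p$-adic and $G/G^0$ is abelian. By \cite[Lemma 4.14 and Theorem 4.17]{GH}, we have $W_G(\sigma)=W(\Phi_1)\rtimes R_\sigma$, and the constituents $\pi_\rho$ of $\Ind_P^G(\sigma)$ are indexed by irreducible projective representations $\rho$ of $R_\sigma$, with $m_{\pi_\rho}=\dim\rho$. Our formula becomes
$$\ff(\pi_\rho)=\frac{\dim\rho}{|R_\sigma|}\cdot\frac{\kappa(\sigma)}{|W(\Phi_1)|}.$$
The first factor is the formal degree of $\rho$ for the counting measure on $R_\sigma$.

\section{Examples}

In these examples $F$ is a $p$-adic field with residue field of order $q$, and $\tau=\operatorname{Ad}$.

\head{Example 7.1}
Let $G=PGL_2(F)$, give $K$ volume one, and take logarithms to the base $q$. For a suitable norm, $\rr(g)$ is the distance by which $g$ moves the base vertex of the tree. Let $\sigma$ be the trivial character of the diagonal torus $M$, and identify $\fa$ with $\mathbb R$ so that $H_M(M)=\mathbb Z$. The Plancherel density is
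$$d(\sigma)\mu(\sigma_\nu)=(1+q^{-1})\,\frac{|1-e^{2i\nu}|^2}{|1-q^{-1}e^{2i\nu}|^2}.$$
Thus $\varpi(\nu)=\nu$, $b=1$, $d(\sigma)c(0)=4q(q+1)/(q-1)^2$, $|W(\sigma)|=2$ and $m_\pi=1$. Formula (1.1) gives
$$\dd=3,\qquad\ff^{-1}=\frac{(q-1)^2}{3q(q+1)}.$$
This can be checked on the spherical vector. The double coset at distance $n\ge1$ has volume $(q+1)q^{n-1}$, and $\Xi$ takes on it the value $q^{-n/2}\big(1+n\frac{q-1}{q+1}\big)$. Summing the volume times $\Xi^2$ over $n<r$ gives the same leading term.

\head{Example 7.2}
Let $G=SL_2(F)$, and let $\sigma$ be a character of order two of the diagonal torus. Here $\Phi_1$ is empty and $R_\sigma=W(\sigma)$ has order two. Both constituents of $I_P(\sigma)$ have $\dd=1$ and $\ff=\kappa(\sigma)/2$. For small $\nu\neq0$ the representation $I_P(\sigma_\nu)$ is irreducible, and its constant $\ff$ tends to $\kappa(\sigma)$ as $\nu\to0$. So at the point of reducibility the constant is shared equally between the two constituents.

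\head{Example 7.3}
Let $G$ be the extension of $SL_2(F)\times SL_2(F)$ by the involution which interchanges the factors. Let $\sigma=\chi\otimes\chi$, where $\chi$ has order two. It is shown in \cite[Example 6.10]{GH} that $R_\sigma=W_G(\sigma)$ is dihedral of order eight, and that $\Ind_P^G(\sigma)$ has four constituents of multiplicity one and one of multiplicity two. All five have $\dd=2$. The first four have $\ff=\kappa(\sigma)/8$, while the last has $\ff=\kappa(\sigma)/4$. Thus $\ff$ is not determined by the inducing data alone.

\end{document}
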